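\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ro}{\mathrm{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\wh}{\widehat}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \emph{#2}\par}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
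\numberwithin{equation}{section}

\title[Graphs over cusps and a sharp positive mass theorem]{Graphs over cusps and a sharp positive mass theorem for asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{volume-renormalized mass; scalar curvature lower bound; Yamabe invariant; Jang equation.}

\begin{document}

\begin{abstract}
We prove the positive mass theorem for the volume-renormalized mass in every dimension $n+1\geq3$, for asymptotically hyperboloidal manifolds of order greater than $n/2$ and of arbitrary topology. More precisely, the infimum of the mass on a given manifold is an explicit function of the Yamabe invariant of its one-point compactification, and only hyperbolic space attains it. The proof transplants the manifold into a hyperbolic cusp and solves there an equation of Jang type, which bounds the mass from below by a nonnegative integral.
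\end{abstract}

\maketitle

\section{Introduction}

The positive mass theorem asserts that an asymptotically Euclidean manifold of nonnegative scalar curvature has positive ADM mass, unless it is Euclidean space. It is due to Schoen and Yau \cite{SY79} in low dimensions and to Witten \cite{Wit81} for spin manifolds. For the general case we refer to \cite{SY22,BW26a}.

This paper treats the corresponding statement for the volume-renormalized mass of Dahl, Kr\"oncke and McCormick \cite{DKM}. Let $n\geq2$, let $b$ be the metric of $\Hyp^{n+1}$, and let $r$ be the distance to the origin. A complete connected manifold $(M^{n+1},g)$ is \emph{asymptotically hyperboloidal of order $\delta$} if there are a compact set $K\subset M$ and a diffeomorphism $\varphi:M\setminus K\to\Hyp^{n+1}\setminus\overline B_R$ such that $h=\varphi_*g-b$ satisfies $\|e^{\delta r}h\|_{C^{2,\alpha}}<\infty$. With $M_r=M\setminus\varphi^{-1}(\Hyp^{n+1}\setminus B_r)$, the mass is
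\begin{equation}\label{mass}
m_{VR}(g)=\lim_{r\to\infty}\bigg[\int_{\pa B_r}(\dv_bh-d\tr_bh)(\pa_r)\,dA_b+2n\big(\Vol_g(M_r)-\Vol_b(B_r)\big)\bigg].
\end{equation}
If $\delta>n/2$ and the scalar curvature satisfies $\Ro\geq-n(n+1)$, the limit exists in $(-\infty,+\infty]$, see \cite{DKM,KOP}. For $\delta>n$ it is $2n$ times the renormalized volume. As in \cite{KOP}, we assume that $\varphi$ extends to the conformal boundary. This makes the mass independent of $\varphi$, and is used for no other purpose.

So far, positivity has been a three-dimensional result. For metrics on $\R^3$ it was derived in \cite{DKM} from a volume comparison theorem of Brendle and Chodosh \cite{BC14}. Kr\"oncke, Oronzio and Pinoy \cite{KOP} used the level sets of a Green function to treat orientable $3$-manifolds without spherical classes in $H_2(M;\mathbb Z)$. Recently McCormick \cite{McC26} removed these topological assumptions. Let $\wh M$ be the closed manifold obtained by gluing a ball to $M_r$ by means of $\varphi$. He showed that $m_{VR}(g)\geq4v_3\|\wh M\|$ in dimension three, where $\|\wh M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. His proof reduces the problem to a form of Schoen's volume conjecture for closed manifolds, which Perelman's work settles in dimension three and which is open in higher dimensions. There, to our knowledge, positivity was known only for conformal or small deformations of the model \cite{DKM}.

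For a closed connected $(n+1)$-manifold $N$ with Yamabe invariant $\sigma(N)$, we set
\begin{equation}\label{defV}
\cV(N)=\inf\big\{\Vol_g(N):\Ro_g\geq-n(n+1)\big\}=\bigg(\frac{\max\{0,-\sigma(N)\}}{n(n+1)}\bigg)^{\frac{n+1}2}.
\end{equation}
The second equality is standard, see for instance \cite{PY99}. Our main result gives the optimal lower bound for the mass in every dimension and on every manifold.

\begin{theorem}\label{thm:PMT}
Let $(M^{n+1},g)$, $n\geq2$, be asymptotically hyperboloidal of order $\delta>n/2$, with $\Ro\geq-n(n+1)$. Then
\begin{equation}\label{main}
m_{VR}(g)\,\geq\,2n\,\cV(\wh M),
\end{equation}
with equality if and only if $(M,g)$ is isometric to $\Hyp^{n+1}$. In particular, the mass is nonnegative and vanishes only for hyperbolic space. Moreover, for every closed connected $(n+1)$-manifold $N$, the infimum of $m_{VR}(g)$ over all such $(M,g)$ with $\wh M$ diffeomorphic to $N$ equals $2n\,\cV(N)$.
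\end{theorem}

\begin{remark}
Neither orientability nor a spin structure is assumed. For orientable $3$-manifolds, Perelman's work gives $\cV(N)=v_3\|N\|$, so \eqref{main} is then McCormick's inequality. If $N$ is a complex surface of general type with minimal model $N_0$, then LeBrun's computation of $\sigma(N)$ in \cite{LeB96} shows that the infimum of the mass is $\frac{4\pi^2}3c_1^2(N_0)$. Schoen's conjecture states that $\cV(N)$ is the hyperbolic volume if $N$ is hyperbolic. We neither use nor prove it.
\end{remark}

Together with the results of \cite{McC26}, Theorem \ref{thm:PMT} also settles \cite[Conjecture 1]{McC26}, which was proved there in dimension three.

\begin{corollary}\label{cor:compact}
Let $(\Omega^{n+1},g)$, $n\geq2$, be compact and connected with $\Ro\geq-n(n+1)$. Assume that $\pa\Omega$ is connected, has mean curvature $H>0$ and sectional curvature greater than $-1$, and is isometric to the boundary of a compact domain $\Omega_o\subset\Hyp^{n+1}$ with mean curvature $H_o$. Then
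\[
\Vol_g(\Omega)-\frac1n\int_{\pa\Omega}H\,dA\,\geq\,\Vol_b(\Omega_o)-\frac1n\int_{\pa\Omega_o}H_o\,dA,
\]
with equality if and only if $(\Omega,g)$ is isometric to $(\Omega_o,b)$.
\end{corollary}

The main ingredient of Theorem \ref{thm:PMT} is the following pointwise inequality. Objects with a check refer to the metric $\check g$.

\begin{theorem}\label{thm:graph}
Let $\mu$ and $f$ be smooth functions on a Riemannian manifold $(W^{n+1},g)$, set $\Theta=(1+|\na f|^2)^{-1/2}$, and assume that
\begin{equation}\label{PDE}
\cJ_\mu(f):=\dv(\Theta\na f)+\mu(1-\Theta^2)=0.
\end{equation}
Then the metric $\check g=g+df\otimes df$ and the vector field $X=\check\na\log\Theta+\mu\Theta\check\na f$ satisfy
\begin{equation}\label{graphineq}
\check\Ro-2\dv_{\check g}X-\frac{n-1}n|X|_{\check g}^2\,\geq\,S-\frac{n+1}n\mu^2\Theta^2+\frac{n+1}n|\check\na\log\Theta|_{\check g}^2,
\end{equation}
where $S=\Ro+\frac{n+1}n\mu^2-2|\na\mu|$.
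\end{theorem}

Let us outline how this is used. We transplant $M$ into a cusp $\TT^n\times\R$ with a large cross-section, and we solve \eqref{PDE} between two horospherical tori, with $\mu$ slightly larger than $n$. If the graph of $f$ is almost vertical along the outer torus, then integration of \eqref{PDE} gives
\[
m_{VR}(g)\,\geq\,2n\int\Theta^2\,dV-o(1).
\]
The existence of such a steep solution is the heart of the proof, and it rests on Gromov's band width inequality. On the other hand, \eqref{graphineq} bounds the Yamabe constant of $\check g$ from below in terms of $\int\Theta^n\,dV$. Since $\Theta^n\leq\Theta^2$, this leads to \eqref{main}.

\begin{remark}
Several ideas come from earlier work. Inequality \eqref{graphineq} is modeled on the identity of Schoen and Yau for Jang's equation \cite{SY81}, which in the present setting has $\mu(1+\Theta^2/n)$ in place of $\mu(1-\Theta^2)$. Jang graphs serve as smooth substitutes for singular hypersurfaces in \cite{BW26b}. The functional $\mathrm{Area}-n\Vol$, which underlies Section \ref{sec:cusp}, was used on toroidal quotients in \cite{ACG08}, and was related to the renormalized volume in dimension three in \cite{Cho16}. Transplanting $M$ into a hyperbolic quotient is also the strategy of \cite{McC26}, where the quotient is closed. The approximation and variation arguments in Section \ref{sec:PMT} are variants of those in \cite{DKM,KOP,McC26}.
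\end{remark}

Section \ref{sec:prelim} collects the facts that we need on the Yamabe invariant and on bands. Theorem \ref{thm:graph} is proved in Section \ref{sec:graph}. In Section \ref{sec:cusp} we solve \eqref{PDE} on cusps and obtain the mass inequality in that setting. Theorem \ref{thm:PMT} and Corollary \ref{cor:compact} are deduced in Section \ref{sec:PMT}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}
Metrics are smooth, $\Delta=\tr\na d$, and the mean curvature of a boundary is the divergence of its outward unit normal. Moreover,
\begin{itemize}
\item $a=\frac{4n}{n-1}$ and $p=\frac{2(n+1)}{n-1}$;
\item $\chi:\R\to[0,1]$ is smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$;
\item $C^{k,\alpha}_\delta=e^{-\delta r}C^{k,\alpha}$ are the weighted H\"older spaces of \cite{Lee06}.
\end{itemize}

\subsection{The Yamabe invariant}
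On a compact $(n+1)$-manifold $(Q,g)$, possibly with boundary, let
\[
E_g(\phi)=\int_Q\big(a|\na\phi|^2+\Ro\,\phi^2\big)\,dV+2\int_{\pa Q}H\phi^2\,dA.
\]
Then $E_{u^{4/(n-1)}g}(\phi)=E_g(u\phi)$. For closed $Q$, we have $\sigma(Q)=\sup_g\inf_\phi E_g(\phi)/\|\phi\|_{L^p}^2$.

We use two forms of the surgery construction of Gromov and Lawson \cite{GL80}, both due to Petean and Yun \cite[Theorem 1 and Section 2]{PY99}. First, if $N_{12}$ is obtained by gluing closed manifolds $N_1$ and $N_2$ along a common submanifold of codimension at least three with trivial normal bundles, then
\begin{equation}\label{PY}
\cV(N_{12})\leq\cV(N_1)+\cV(N_2).
\end{equation}
Second, two Riemannian manifolds can be joined by a neck of arbitrarily small volume, replacing two arbitrarily small balls, with an arbitrarily small loss in the lower bound for $\Ro$.

\begin{lemma}\label{lem:surgery}
Every closed connected $(n+1)$-manifold $N$ satisfies $\cV(N)\leq\cV\big(N\#(\TT^{n-2}\times\SSS^3)\big)$.
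\end{lemma}

\begin{proof}
Let $N_k=N\#(\TT^k\times\SSS^{j})$, where $j=n+1-k$, so that $N_0=N$. For $1\leq k\leq n-2$, we glue $N_k$ along $\TT^k\times\{\mathrm{pt}\}$ to $P=\TT^{k-1}\times\SSS^{j+1}$ along $\TT^{k-1}\times\SSS^1$. The codimension is $j\geq3$. The result is $N_{k-1}$, because $(\SSS^1\times D^j)\cup(D^2\times\SSS^{j-1})=\SSS^{j+1}$. Since $\cV(P)=0$, \eqref{PY} gives $\cV(N_{k-1})\leq\cV(N_k)$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let the closed manifold $Q$ be obtained by gluing compact manifolds $(Q_1,g_1)$ and $(Q_2,g_2)$ along an isometry of their boundaries, and let $\Lambda\geq0$. If $E_{g_1}(\phi)+E_{g_2}(\phi)\geq-\Lambda\|\phi\|^2_{L^p}$ for all Lipschitz functions $\phi$ on $Q$, then $\sigma(Q)\geq-\Lambda$.
\end{lemma}

\begin{proof}
The hypothesis is preserved if we replace $g_1$ by $u^{4/(n-1)}g_1$ with $u=1$ on $\pa Q_1$. Choosing the normal derivative of $u$ suitably, we may assume that the two mean curvatures add up to zero. By \cite[Section 3]{Mia02}, the glued metric $g$ is then a uniform limit of smooth metrics $g_j$ whose scalar curvatures are uniformly bounded and converge to $\Ro_g$ almost everywhere, hence in $L^{(n+1)/2}$. By H\"older's inequality, there are $\theta_j\to0$ such that
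\[
E_{g_j}(\phi)\geq(1-\theta_j)\big(E_{g_1}(\phi)+E_{g_2}(\phi)\big)-\theta_j\|\phi\|_{L^p}^2
\]
for all $\phi$. The claim follows.
\end{proof}

\subsection{The band width inequality}
A compact oriented $d$-manifold $U$ with $\pa U=\pa_0U\sqcup\pa_1U$ is an \emph{overtorical band} if there is a map $U\to\TT^{d-1}\times[0,1]$ of nonzero degree which sends $\pa_iU$ to $\TT^{d-1}\times\{i\}$ for $i=0,1$.

\begin{theorem}[{Gromov \cite[Section 2]{Gro18}}]\label{thm:width}
For every $d\geq2$ and $S_0>0$ there is $D>0$ such that $\mathrm{dist}(\pa_0U,\pa_1U)\leq D$ for every $d$-dimensional overtorical Riemannian band $U$ with $\Ro\geq S_0$.
\end{theorem}

One can take $D=2\pi/\sqrt{S_0}$, but the value does not matter here. For $d>8$, Gromov's proof relies on \cite{SY22}. Width inequalities in all dimensions have since been proved by a different treatment of the singularities, see Bi and Zhu \cite{BZ26} and Jia \cite[Theorem A.4]{Jia26}.

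\section{A scalar curvature inequality for graphs}\label{sec:graph}

We identify $(W,\check g)$ with the graph of $f$ in $(W\times\R,\bar g=g+ds^2)$. Let $\nn=\Theta(\pa_s-\na f)$ be its upward unit normal, $A=\bar\na\nn$ its second fundamental form, and $H=\tr A$. In terms of the vector field $Z=-\Theta\na f$ on $W$, equation \eqref{PDE} reads
\begin{equation}\label{Hz}
H=\dv_gZ=\mu z,\qquad\text{where}\quad z=1-\Theta^2=|Z|_g^2.
\end{equation}
Note also that $d\check V=\Theta^{-1}dV$.

\begin{proof}[Proof of Theorem \ref{thm:graph}]
In this proof, norms and divergences refer to $\check g$. The field $Y=\check\na f=\pa_s-\Theta\nn$ satisfies $|Y|^2=z$. Since $\pa_s$ is parallel, we have $\check\na\Theta=A(Y)$ and $\check\na Y=-\Theta A$, so that $\dv Y=-\Theta H$. The Codazzi and Gauss equations give
\begin{equation}\label{jacobi}
\check\Delta\Theta=dH(Y)-\Theta\big(|A|^2+\overline\Ric(\nn,\nn)\big),\qquad\check\Ro=\Ro-2\,\overline\Ric(\nn,\nn)+H^2-|A|^2.
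\end{equation}
Write $Y=\sqrt z\,e_1$ with a unit vector $e_1$, and $A_{11}=A(e_1,e_1)$. Then $d\Theta(Y)=zA_{11}$ and $d\mu(Y)=-\Theta\,d\mu(\nn)$, so \eqref{Hz} yields
\begin{equation}\label{dH}
dH(Y)=-\Theta z\big(d\mu(\nn)+2\mu A_{11}\big).
\end{equation}
Consequently,
\begin{align*}
\check\Ro-2\Theta^{-1}\check\Delta\Theta&=\Ro+H^2+|A|^2+2z\,d\mu(\nn)+4\mu zA_{11},\\
\dv X&=\Theta^{-1}\check\Delta\Theta-|\check\na\log\Theta|^2-\Theta^2d\mu(\nn)+\mu zA_{11}-\mu^2\Theta^2z,\\
|X|^2&=|\check\na\log\Theta|^2+2\mu zA_{11}+\mu^2\Theta^2z.
\end{align*}
The left-hand side of \eqref{graphineq} is therefore equal to
\[
\Ro+2\,d\mu(\nn)+H^2+|A|^2+\frac2nHA_{11}+\frac{n+1}n\mu^2\Theta^2z+\frac{n+1}n|\check\na\log\Theta|^2.
\]
Now $|A|^2\geq\frac1n(H-A_{11})^2\geq\frac1nH^2-\frac2nHA_{11}$, and $H^2+\mu^2\Theta^2z=\mu^2(1-\Theta^2)$. Since $|d\mu(\nn)|\leq|\na\mu|_g$, the inequality follows.
\end{proof}

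\begin{corollary}\label{cor:energy}
Assume in addition that $W$ is compact, that $S\geq0$, and that $f$ is locally constant on $\pa W$. Let $\eta$ and $H_\pa$ be the outward unit normal and the mean curvature of $\pa W$ with respect to $g$. Then, for all Lipschitz functions $\phi$,
\[
E_{\check g}(\phi)\geq-\frac{n+1}n\int_W\mu^2\Theta^2\phi^2\,d\check V+2\int_{\pa W}B\,\phi^2\,dA,\qquad\text{where}\quad B=\Theta^{-1}H_\pa+\mu\,\pa_\eta f.
\]
\end{corollary}

\begin{proof}
We multiply \eqref{graphineq} by $\phi^2$, integrate by parts, and use
\[
\tfrac{n-1}n|X|^2\phi^2-4\phi\,d\phi(X)\geq-a|\check\na\phi|^2.
\]
This gives the claim with $B=\check H_\pa+\check g(X,\check\eta)$. On $\pa W$ we have $\check\eta=\Theta\eta$, $\check H_\pa=\Theta H_\pa$ and $Y=\Theta(\pa_\eta f)\check\eta$. The trace of $A$ over $T\pa W$ is $-\Theta(\pa_\eta f)H_\pa$. Hence
\[
\check g(X,\check\eta)=(\pa_\eta f)\big(\mu z+\Theta(\pa_\eta f)H_\pa\big)+\mu\Theta^2\pa_\eta f=\mu\,\pa_\eta f+\Theta(\pa_\eta f)^2H_\pa,
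\]
and $\Theta\big(1+(\pa_\eta f)^2\big)=\Theta^{-1}$.
\end{proof}

We also need the usual density estimate for graphs of bounded mean curvature.

\begin{lemma}\label{lem:density}
There is $c_0=c_0(n)>0$ with the following property. If $f$ solves \eqref{PDE} with $0\leq\mu\leq n+1$ on a ball $B_1(x)\subset\Hyp^{n+1}$, then each of the sets $\{f>f(x)-1\}$ and $\{f<f(x)+1\}$ has volume at least $c_0$.
\end{lemma}

\begin{proof}
Let $\mathcal B_\rho$, $\rho\leq1$, be the ball about $(x,f(x))$ in $\Hyp^{n+1}\times\R$. Let $v(\rho)>0$ be the volume of the part of $\mathcal B_\rho$ on one fixed side of the graph. Extended by vertical translation, $\nn$ is a unit vector field with $|\dv\nn|\leq n+1$. By the divergence theorem, the area of the graph in $\mathcal B_\rho$ is at most $v'+(n+1)v$ for almost every $\rho$. The isoperimetric inequality gives $c\,v^{\frac{n+1}{n+2}}\leq2v'+(n+1)v$ with $c=c(n)>0$. Integrating, we find $v(1)\geq2c_0$ for some $c_0(n)>0$. It remains to project to $B_1(x)$, along fibers of length at most $2$.
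\end{proof}

\section{Estimates for graphs over a cusp}\label{sec:cusp}

Let $N$ be a closed connected $(n+1)$-manifold. Let $W$ be the connected sum of $\TT^n\times[t_-,\infty)$ and $N$, formed inside $\{t_-+1<t<0\}$. We call $(W,g,\mu)$ an \emph{admissible cusp over $N$} if the following conditions hold.
\begin{enumerate}
\item[(A1)] On $\{t\leq t_-+1\}$ and on $\{t\geq0\}$, the metric is $g=b=dt^2+e^{2t}g_\TT$. Here $(\TT^n,g_\TT)$ is a product of circles of length $\ell\geq1$, and $\ell e^{t_-}\leq2\pi/n$.
\item[(A2)] $n<\mu\leq n+1$ and $S=\Ro+\frac{n+1}n\mu^2-2|\na\mu|>0$ on $W$.
\item[(A3)] $\mu=n+\varepsilon e^{-\beta t}$ on $\{t\geq0\}$ for some $\varepsilon>0$ and $\beta>n$, and $\int_{\{t\geq0\}}(\mu-n)\,dV\leq c_0/8$.
\end{enumerate}
By (A1), unit balls centered in $\{t\geq2\}$ are isometric to unit balls of $\Hyp^{n+1}$. For $T\geq0$, let $W_T$ be the compact region bounded by $\pa_-=\{t=t_-\}$ and $\pa_+=\{t=T\}$. We define
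\[
\cM=n\big(\Vol_g(W_0)-\Vol_b(\TT^n\times[t_-,0])\big)+\int_W(\mu-n)\,dV.
\]
Since $n\Vol_b(\TT^n\times[t_-,T])=|\pa_+|-|\pa_-|$, we have
\begin{equation}\label{Mbound}
\int_{W_T}\mu\,dV-|\pa_+|+|\pa_-|\leq\cM.
\end{equation}
The goal of this section is the following result.

\begin{theorem}\label{thm:cusp}
Every admissible cusp over $N$ satisfies $\cM\geq n\,(n/\sup\mu)^n\,\cV(N)$.
\end{theorem}

\subsection{The Dirichlet problem}
For $L>0$ and a smooth function $\tilde\mu\geq n$, we consider the problem
\begin{equation}\label{Dir}
\cJ_{\tilde\mu}(f)=0\ \text{ in }W_T,\qquad f=0\ \text{ on }\pa_-,\qquad f=-L\ \text{ on }\pa_+.
\end{equation}
The operator $\cJ_{\tilde\mu}$ is elliptic and involves only derivatives of $f$, so it obeys the comparison principle \cite[Theorem 10.1]{GT}. Constants are solutions, hence $-L\leq f\leq0$.

Where $g=b$, there are explicit barriers. If $\xi(t)>0$ and $w(t)$ satisfies $w'=-(\xi(2+\xi))^{-1/2}$, then the field $Z$ associated with $w$ is $(1+\xi)^{-1}\pa_t$, and
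\begin{equation}\label{radial}
\cJ_{\tilde\mu}(w)=(1+\xi)^{-2}\big(\xi'-n\xi+\tilde\mu-n\big).
\end{equation}
Thus $\xi=\lambda e^{nt}$, $\lambda>0$, gives a subsolution, and a solution where $\tilde\mu=n$. As $\lambda\to0$, the decrease of $w$ over any fixed interval tends to infinity.

\begin{lemma}\label{lem:exist}
Let $0\leq\tau<T$. Suppose that $\cJ_{\tilde\mu}(w)=0$ on $\{\tau\leq t\leq T\}$ for a function $w(t)$ with $w(\tau)-w(T)\geq L$. Then \eqref{Dir} has a smooth solution, and $|\na f|\leq|w'(T)|$ on $\pa_+$.
\end{lemma}

\begin{proof}
Let $f$ be a solution with $L$ replaced by some $L'\in[0,L]$. On $\{\tau\leq t\leq T\}$ we have $0\leq f+L'\leq w-w(T)$, which gives the bound on $\pa_+$. On $\{t\leq t_-+1\}$ we have $w_-\leq f\leq0$, where $w_-$ is one of the above subsolutions with $w_-(t_-)=0$ and $w_-(t_-+1)\leq-L$. This bounds $|\na f|$ on $\pa_-$.

At an interior minimum of $\log\Theta+\lambda f$ we have $\check\na\log\Theta=-\lambda Y$. There, \eqref{jacobi}, \eqref{dH} and $\check\Delta f=-\Theta\tilde\mu z$ give
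\[
0\leq\check\Delta(\log\Theta+\lambda f)\leq C+(\lambda\tilde\mu\Theta-\lambda^2)z,
\]
where $C$ depends only on $\Ric$ and $\na\tilde\mu$. For a fixed large $\lambda$, this forces $z\leq1/2$ at that point. Hence $|\na f|$ is bounded on $W_T$, uniformly in $L'$. The $C^{1,\alpha}$ estimates of \cite[Chapter 13]{GT} and Schauder theory bound all derivatives of $f$. The linearized operator has no term of order zero and is therefore invertible. The continuity method in $L'$, starting from $f=0$, completes the proof.
\end{proof}

\subsection{A uniform lower bound}
The next estimate says that a solution has to lose almost all of its height near infinity.

\begin{proposition}\label{prop:key}
For every admissible cusp there are $T_1$ and $C_*$ with the following property. If $T\geq T_1$, $L>0$, and $f$ solves \eqref{Dir} with $\tilde\mu=\mu$, then $f\geq-C_*$ on $\{t=2\}$.
\end{proposition}

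\begin{proof}
We will fix $T_0\geq4$ in Step 4, depending only on the cusp. Set $T_1=T_0+2$.

\step{1}{Reduction to a problem on $W_{T_1}$.}
Let $\tilde\mu=n+\chi(t-T_0)(\mu-n)$. Then $n\leq\tilde\mu\leq\mu$, with $\tilde\mu=\mu$ on $W_{T_0}$ and $\tilde\mu=n$ for $t\geq T_1-1$. By \eqref{radial} and Lemma \ref{lem:exist}, problem \eqref{Dir} for $\tilde\mu$ on $W_{T_1}$ has a solution $\tilde f$, whatever the value of $L$. Since $\cJ_\mu(\tilde f)\geq0$ and $f\geq-L$, we have $f\geq\tilde f$. It therefore suffices to bound
\[
m=\min_{\{t=2\}}\tilde f
\]
from below, independently of $L$. From now on, $\Theta$, $Z$, $X$ and $\check g$ are those of $\tilde f$.

\step{2}{There is a level set which is almost horizontal in $\{t\geq1\}$.}
For a regular value $s\in(-L,0)$, let $\Omega=\{\tilde f>s\}$, $\Sigma=\{\tilde f=s\}$ and $d(s)=\int_\Sigma(1-|Z|)\,dA$. By the coarea formula,
\[
\int_{-L}^0d(s)\,ds\leq\int_{W_{T_1}}|\na\tilde f|\,(1-|Z|)\,dV\leq\Vol(W_{T_1}).
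\]
Let $k=3+8c_0^{-1}e^{2T_1}\Vol(W_{T_1})$. We may assume that $m+k<0$. Then we can fix a regular value $s\in(m+1,m+k-1)$ with $e^{2T_1}d(s)\leq c_0/8$.

Let $\nu=Z/|Z|$ be the outward normal of $\Omega$ along $\Sigma$, and $\nu_t=\langle\nu,\pa_t\rangle$. Let $\psi(t)\leq e^{2t}$ be Lipschitz and nondecreasing, with $\psi=0$ on $W_0$. The divergence theorem for $\psi Z$ and for $\psi\pa_t$ gives
\begin{equation}\label{twodiv}
\int_\Sigma\psi|Z|\,dA\leq\int_\Omega(\mu\psi+\psi')\,dV,\qquad\int_\Sigma\psi\,\nu_t\,dA=\int_\Omega(n\psi+\psi')\,dV.
\end{equation}
Subtracting, we obtain
\begin{equation}\label{excess}
\int_\Sigma\psi\,(1-\nu_t)\,dA\leq\int_\Omega\psi\,(\mu-n)\,dV+\frac{c_0}8.
\end{equation}
For $\psi_0=\min\{\max\{t,0\},1\}$, this and (A3) imply
\begin{equation}\label{excess0}
\int_\Sigma\psi_0\,(1-\nu_t)\,dA\leq\frac{c_0}4.
\end{equation}

\step{3}{The volume $V=\Vol(\Omega\cap\{t>3\})$ is bounded by a constant $V_0$ independent of $T_0$ and $L$.}
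In this step, all constants are independent of $T_0$ and $L$. We apply Lemma \ref{lem:density} at a point of $\{t=2\}$ where $\tilde f=m$. It yields $t_1\in(1,3)$ such that $\{\tilde f<s\}\cap\{t=t_1\}$ has area at least $c_0/2$. If the ray in direction $\pa_t$ from a point of this set meets $\Omega$, then it first meets $\Sigma$ at a point where $\nu_t\leq0$. By \eqref{excess0}, such points of $\Sigma$ have total area at most $c_0/4$. Projecting them down to $\{t=t_1\}$ does not increase area. Hence there is a set $F\subset\TT^n$, of $g_\TT$-measure at least $e^{-3n}c_0/4$, such that $F\times[3,T_1]$ is disjoint from $\Omega$.

The $L^1$ Poincar\'e inequality on $(\TT^n,g_\TT)$ now gives $c_1>0$ such that
\[
c_1\,\mathcal H^n(\Omega\cap\{t=\tau\})\leq e^\tau\,\mathcal H^{n-1}(\Sigma\cap\{t=\tau\})\qquad\text{for almost every }\tau>3.
\]
We integrate in $\tau$ and write $\Sigma'=\Sigma\cap\{t>3\}$. By the coarea formula and $1-\nu_t^2\leq2(1-\nu_t)$,
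\[
c_1V\leq\int_{\Sigma'}e^t\sqrt{1-\nu_t^2}\,dA\leq\frac{c_1}{2n}|\Sigma'|+\frac n{c_1}\int_{\Sigma'}e^{2t}(1-\nu_t)\,dA.
\]
The identity in \eqref{twodiv} with $\psi=\psi_0$, together with \eqref{excess0}, shows that $|\Sigma'|\leq nV+C$. Applying \eqref{excess} with $\psi=e^{2t}\psi_0$, we conclude that
\[
\frac{c_1}2V\leq C+C\int_{\Omega\cap\{t>0\}}e^{(2-\beta)t}\,dV.
\]
Since $\beta>n\geq2$, the integrand tends to zero as $t\to\infty$. So the right-hand side is at most $C'+c_1V/4$, and the claim follows.

\step{4}{For a suitable $T_0$, the set $\{\tilde f\geq m+k\}$ is contained in $W_{T_0}$.}
Let $T_0=4+2\lceil V_0/c_0\rceil$. By Step 3, there is $t_2\in\{4,6,\dots,T_0\}$ with $\Vol(\Omega\cap\{|t-t_2|<1\})<c_0$. Lemma \ref{lem:density} then implies $\tilde f<s+1<m+k$ on $\{t=t_2\}$. By the comparison principle, the same bound holds on $\{t\geq t_2\}$.

\step{5}{The number $|m+k|$ is bounded independently of $L$.}
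In this step, constants may depend on $T_0$, but not on $L$. On $W_{T_0}$ we have $\tilde\mu=\mu$ and $S\geq2S_0$ for some $S_0>0$. Since $|\check\na\log\Theta|^2\geq\frac34|X|^2-3\mu^2\Theta^2$ and $\frac{n-1}n+\frac{3(n+1)}{4n}\geq\frac32$, Theorem \ref{thm:graph} gives
\[
\check\Ro-2\dv_{\check g}X-\tfrac32|X|^2\geq2S_0-C\Theta^2\qquad\text{on }W_{T_0}.
\]
Let $I\subset(m+k,0)$ be an open interval, and let $\phi$ have compact support in $U=\tilde f^{-1}(I)$. By Step 4 and integration by parts,
\[
\int_U\big(\tfrac83|\check\na\phi|^2+\check\Ro\,\phi^2\big)\,d\check V\geq\int_U(2S_0-C\Theta^2)\,\phi^2\,d\check V.
\]
We embed $W_{T_1}$ isometrically into a Euclidean space. The mean curvature vector of the graph is then bounded independently of $L$. We also have $\int_U\Theta^{n+1}\,d\check V\leq\Vol_g(U)$. Thus the inequalities of H\"older and Michael--Simon \cite{MS73} give
\[
\int_U\Theta^2\phi^2\,d\check V\leq C\,\Vol_g(U)^{\frac2{n+1}}\int_U\big(|\check\na\phi|^2+\phi^2\big)\,d\check V.
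\]
Consequently, there is $\theta>0$ such that $\Vol_g(U)\leq\theta$ implies
\begin{equation}\label{spectral}
\int_U\big(3|\check\na\phi|^2+\check\Ro\,\phi^2\big)\,d\check V\geq S_0\int_U\phi^2\,d\check V.
\end{equation}

Let $D$ be given by Theorem \ref{thm:width} for $d=n+4$, and suppose that
\[
|m+k|>(D+1)\big(1+\Vol(W_{T_1})/\theta\big).
\]
Then we can choose $I$ of length $D+1$ with $\Vol_g(U)\leq\theta$. We pick regular values $s_1<s_2$ in $I$ with $s_2-s_1>D$, and set $U'=\tilde f^{-1}([s_1,s_2])$. By \eqref{spectral}, the first Dirichlet eigenfunctions of the components of a slightly larger domain provide a function $u>0$ on $U'$ with $-3\check\Delta u+\check\Ro u\geq S_0u$. If $g_0$ is a flat metric on $\TT^3$, then $\check g+u\,g_0$ is a metric on $U'\times\TT^3$ with scalar curvature
\[
\check\Ro-3u^{-1}\check\Delta u\geq S_0.
\]
Since $|\check\na\tilde f|\leq1$, the boundary parts $\{\tilde f=s_1\}$ and $\{\tilde f=s_2\}$ are at distance greater than $D$.

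Let $\Phi:W\to\TT^n$ be a map which is constant near the summand $N$ and equals the projection near $\pa_-$. If $W$ is orientable, then $(\Phi,\tilde f):W_{T_1}\to\TT^n\times[-L,0]$ has degree $\pm1$, as one sees on $\pa_-$. The same holds for its restriction $U'\to\TT^n\times[s_1,s_2]$. So some component of $U'\times\TT^3$ is an overtorical band, which contradicts Theorem \ref{thm:width}. If $W$ is not orientable, we lift everything to the orientation cover. The complement of the summand $N$ lifts to two copies of itself. We use $\Phi$ on one copy and extend it by a constant. The degree is again $\pm1$, and we reach the same contradiction.
\end{proof}

\subsection{The mass inequality for cusps}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Let $T$ be large. In this proof, constants are independent of $T$.

\step{1}{For a suitable $L$, problem \eqref{Dir} with $\tilde\mu=\mu$ has a solution such that
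\begin{equation}\label{slopes}
|\na f|\leq Ce^{\beta T/2}\qquad\text{and}\qquad1-|Z|\leq Ce^{-\beta T}\qquad\text{on }\pa_+.
\end{equation}}
By \eqref{radial} and (A3), the functions
\[
\xi_0=\frac\varepsilon{n+\beta}\,e^{-\beta t}\qquad\text{and}\qquad\xi_1=\xi_0+\xi_0(T)\,e^{n(t-T)}
\]
define solutions $w_0$ and $w_1$ of \eqref{PDE} on $\{2\leq t\leq T\}$. We normalize them by $w_0(2)=0$ and $w_1(T)=w_0(T)$, and we set $L=-w_0(T)$. Lemma \ref{lem:exist} provides the solution $f$ and the first estimate.

We have $\xi_1\geq\xi_0$ everywhere, and $\xi_1\geq(1+e^{-n-\beta})\xi_0$ on $[T-1,T]$. Therefore
\[
-w_1(2)=\int_2^T\big(|w_0'|-|w_1'|\big)\,dt\geq c\,e^{\beta T/2}
\]
for some $c>0$. For large $T$, Proposition \ref{prop:key} shows that $f\geq w_1$ on $\{t=2\}$, and hence on $\{2\leq t\leq T\}$. Since $f=w_1$ on $\pa_+$, we get $|Z|\geq(1+\xi_1(T))^{-1}$ there. This is the second estimate.

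\step{2}{We have $\int_{W_T}\mu\Theta^2\,dV\leq\cM+Ce^{(n-\beta)T}$.}
Integrating \eqref{Hz}, we find
\[
\int_{W_T}\mu\Theta^2\,dV=\int_{W_T}\mu\,dV-\int_{\pa_+}|Z|\,dA+\int_{\pa_-}|Z|\,dA.
\]
The claim follows from \eqref{Mbound}, \eqref{slopes} and $|\pa_+|=\ell^ne^{nT}$. In particular, letting $T\to\infty$ already shows that $\cM\geq0$.

\step{3}{We have $\cV(N)\leq\int_{W_T}(\mu/n)^{n+1}\Theta^n\,dV$.}
The metrics $g$ and $\check g$ induce the same flat metrics on $\pa_\pm$. We attach a flat manifold $D^2\times\TT^{n-1}$ to each boundary component of $(W_T,\check g)$, filling the first circle at $\pa_-$ and the second circle at $\pa_+$. The result is $Q=N\#(\TT^{n-2}\times\SSS^3)$. The two caps have boundary mean curvatures $2\pi e^{-t_-}/\ell\geq n$ and $2\pi e^{-T}/\ell$, respectively. The function $B$ of Corollary \ref{cor:energy} satisfies
\begin{align*}
B&=\mu|\na f|-n\sqrt{1+|\na f|^2}\geq-n&&\text{on }\pa_-,\\
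B&=n\sqrt{1+|\na f|^2}-\mu|\na f|\geq-(\mu-n)|\na f|\geq-Ce^{-\beta T/2}&&\text{on }\pa_+.
\end{align*}
Since $\beta>2$, the boundary terms of the caps compensate those of $W_T$ when $T$ is large. By Corollary \ref{cor:energy} and H\"older's inequality, Lemma \ref{lem:glue} applies with
\[
\Lambda=\frac{n+1}n\bigg(\int_{W_T}(\mu\Theta)^{n+1}\,d\check V\bigg)^{\frac2{n+1}}.
\]
As $d\check V=\Theta^{-1}dV$, the claim follows from \eqref{defV} and Lemma \ref{lem:surgery}.

\smallskip
Finally, $\Theta^n\leq\Theta^2$. Steps 2 and 3 thus give $n\cV(N)\leq(\sup\mu/n)^n\big(\cM+Ce^{(n-\beta)T}\big)$, and we let $T\to\infty$.
\end{proof}

\section{A positive mass theorem in all dimensions}\label{sec:PMT}

We identify the end of $M$ with $\Hyp^{n+1}\setminus\overline B_R$ by means of $\varphi$. The following lemma records the effect on the mass of a conformal correction of the scalar curvature.

\begin{lemma}\label{lem:conf}
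Let $(M,g)$ be asymptotically hyperboloidal of order $\delta>n/2$, with finite mass. Let $q\in C^\infty_c(M)$ satisfy $|q|\leq1$ and $\Ro_g+n(n+1)\geq q$. Then there is a smooth function $v$ with $|v|\leq1/2$, lying in $C^{2,\alpha}_\gamma$ for all $\gamma<n+1$, such that $\tilde g=(1+v)^{4/(n-1)}g$ satisfies $\Ro_{\tilde g}\geq-n(n+1)$ and
\[
\bigg|m_{VR}(\tilde g)-m_{VR}(g)+\int_Mq\,dV\bigg|\leq C(n)\int_Mq^2\,dV.
\]
\end{lemma}

\begin{proof}
We solve
\begin{equation}\label{lin}
-a\Delta v+\big(a(n+1)+q\big)v=-q
\end{equation}
by exhaustion with Dirichlet conditions. The potential is larger than $2$, so $|v|\leq1/2$ and $\|v\|_{L^2}\leq\|q\|_{L^2}$. For $0<\gamma<n+1$, the function $e^{-\gamma r}$ is a supersolution outside a compact set, since $\gamma^2-n\gamma<n+1$. With Schauder estimates, this gives $v\in C^{2,\alpha}_\gamma$.

Let $u=1+v$. We have $u^{p-1}\geq1+(p-1)v$ and $n(n+1)(p-2)=a(n+1)$. Hence
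\[
\big(\Ro_{\tilde g}+n(n+1)\big)u^{p-1}=-a\Delta v+\Ro_gu+n(n+1)u^{p-1}\geq-a\Delta v+qu+a(n+1)v=0.
\]
Taking $\gamma>n$, we see that $v$ does not affect the boundary integral in \eqref{mass} in the limit, and that $\int\Delta v\,dV=0$. Since $2np=a(n+1)$,
\[
m_{VR}(\tilde g)-m_{VR}(g)=2n\int_M(u^p-1)\,dV=a(n+1)\int_Mv\,dV+O(\|v\|_{L^2}^2).
\]
By \eqref{lin}, $a(n+1)\int v\,dV=-\int q\,dV-\int qv\,dV$, and the estimate follows.
\end{proof}

\begin{proposition}\label{prop:ineq}
Under the assumptions of Theorem \ref{thm:PMT}, inequality \eqref{main} holds.
\end{proposition}

\begin{proof}
We may assume that the mass is finite.

\step{1}{It suffices to treat the case $n<\delta<n+1$.}
Let $\chi_\rho=\chi(r-\rho)$, and let $g_\rho$ be equal to $b+\chi_\rho h$ on the end and to $g$ elsewhere. The function
\[
q_\rho=\Ro_{g_\rho}+n(n+1)-\chi_\rho\big(\Ro_g+n(n+1)\big)
\]
is supported in $\{\rho\leq r\leq\rho+1\}$, is of size $O(e^{-\delta\rho})$, and satisfies $q_\rho\leq\Ro_{g_\rho}+n(n+1)$.

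Write $\mathbb U(h)=\dv_bh-d\tr_bh$. The linearization of the scalar curvature at $b$ is $\dv_b\mathbb U(h)+n\tr_bh$. Therefore
\[
q_\rho=\dv_b\big(\mathbb U(\chi_\rho h)-\chi_\rho\mathbb U(h)\big)+\chi_\rho'\,\mathbb U(h)(\pa_r)+O(e^{-2\delta\rho}),
\]
and the first term has integral zero. Moreover, $dV_{g_\rho}-dV_b=\chi_\rho(dV_g-dV_b)+O(e^{-2\delta\rho})\,dV_b$ on the annulus. Let $m(r)$ denote the expression in brackets in \eqref{mass}. Integrating the volume term by parts in $r$, we obtain
\[
m_{VR}(g_\rho)-\int_Mq_\rho\,dV_{g_\rho}=\int_\rho^{\rho+1}\big(-\chi_\rho'(r)\big)\,m(r)\,dr+O(e^{(n-2\delta)\rho})\longrightarrow m_{VR}(g)
\]
as $\rho\to\infty$. We also have $\int q_\rho^2\,dV=O(e^{(n-2\delta)\rho})\to0$. Lemma \ref{lem:conf}, applied to $g_\rho$ and $q_\rho$, yields metrics on $M$ with $\Ro\geq-n(n+1)$ whose masses converge to $m_{VR}(g)$. They are asymptotically hyperboloidal of every order less than $n+1$.

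\step{2}{If $n<\delta<n+1$, there are admissible cusps over $\wh M$ with $\sup\mu\to n$ and $\cM\to\frac12m_{VR}(g)$.}
We use the half-space model $b=y^{-2}(|dx|^2+dy^2)$, with origin $(0,1)$, and set $t=-\log y$. Then $b=dt^2+e^{2t}|dx|^2$ and
\begin{equation}\label{halfspace}
e^{-r}\leq\frac{2y}{1+|x|^2+y^2}.
\end{equation}
Fix $\beta\in(n,\delta)$ and $\kappa>1$ with $\kappa\beta<n+1$. Fix $t_0>R+1$ so large that $|dt|_{b+\zeta h}\leq\kappa$ on $\{t\geq t_0\}$ for all $\zeta\in[0,1]$. Let $\omega(t)>0$ be smooth with $-\beta\omega\leq\omega'\leq0$, equal to $1$ for $t\leq t_0$, and equal to a multiple of $e^{-\beta t}$ for $t\geq t_0+1$. We extend $\omega$ by $1$ to all of $M$.

For large $\lambda$, define $t_1$ by $e^{-(\delta-\beta)t_1}=\lambda^{-\delta}$, and set
\[
\mu=n+\lambda^{-\beta}\omega,\qquad\zeta=\chi\big(\lambda^{-1}|(x,y)|-1\big)\,\chi(t-t_1).
\]
Let $g'$ be equal to $b+\zeta h$ on the end and to $g$ elsewhere. The function $\zeta$ has compact support, and its $C^2$ norm with respect to $b$ is bounded independently of $\lambda$. Hence $\Ro_{g'}\geq-n(n+1)-Ce^{-\delta r}$, and the error term is needed only where $\lambda\leq|(x,y)|\leq2\lambda$ or $t\geq t_1$. In the first region, \eqref{halfspace} gives $e^{-\delta r}\leq C\lambda^{-\delta}(y/\lambda)^\delta\leq C\lambda^{-\delta}\omega$. In the second region, it gives $e^{-\delta r}\leq Ce^{-\delta t}\leq C\lambda^{-\delta}\omega$. Thus, for large $\lambda$,
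\[
\Ro_{g'}+\frac{n+1}n\mu^2-2|\na\mu|_{g'}\geq\big(2(n+1-\kappa\beta)\lambda^{-\beta}-C\lambda^{-\delta}\big)\,\omega>0.
\]

Since $g'=b$ for $|(x,y)|\geq2\lambda$, we can restrict to $\{|x_i|\leq3\lambda,\ i=1,\dots,n\}$ and identify opposite faces. This produces $(\TT^n\times\R)\#\wh M$, with a metric equal to $b$ outside a compact set, and with
\[
\int(\mu-n)\,dV\leq C\lambda^{n-\beta}.
\]
We move the origin of $t$ far towards $+\infty$, rescaling $g_\TT$ accordingly, and we cut off the cusp at a very negative $t_-$. Then (A1)--(A3) hold. As $\lambda\to\infty$, we have $\sup\mu\to n$. Since $h$ is integrable and $\zeta\to1$ pointwise, we also have
\[
\cM\longrightarrow n\lim_{r\to\infty}\big(\Vol_g(M_r)-\Vol_b(B_r)\big)=\tfrac12m_{VR}(g).
\]

\smallskip
The proposition now follows from Theorem \ref{thm:cusp}.
\end{proof}

For the equality case we need the rigidity of Einstein metrics. It is well known under stronger assumptions at infinity, see \cite{Qin03,DJ10,LQS17}. We include a proof for our decay rate.

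\begin{proposition}\label{prop:einstein}
If $(M,g)$ is asymptotically hyperboloidal of order $\delta>n/2$ and $\Ric=-ng$, then $(M,g)$ is isometric to $\Hyp^{n+1}$.
\end{proposition}

\begin{proof}
If $n=2$, then $g$ has constant curvature $-1$. The end of $M$ is simply connected, so it lifts to $|\pi_1(M)|$ ends of $\Hyp^3$. Hence $\pi_1(M)$ is trivial. From now on, let $n\geq3$.

\step{1}{In a suitable chart, $|g-b|_b=O(e^{-\beta r})$ for some $\beta\in(2,n)$.}
This is automatic unless $n=3$ and $\delta\leq2$. In that case we use the harmonic gauge, as in \cite{CDLS05}. On $\Hyp^{n+1}$, the operator $\na^*\na+n$ on vector fields and the Lichnerowicz operator $\Delta_L+2n$ on symmetric $2$-tensors are isomorphisms $C^{j+2,\alpha}_\gamma\to C^{j,\alpha}_\gamma$ for $0<\gamma<n$, see \cite[Theorem C, Propositions D and E]{Lee06}.

Fix $\gamma\in(3/2,\delta)$. For large $\rho$, the metric $g'=b+(1-\chi_\rho)h$ on $\Hyp^4$ is close to $b$ in $C^{2,\alpha}_\gamma$. By the first isomorphism and the implicit function theorem, there is a harmonic diffeomorphism $\Psi=\exp^b(P):(\Hyp^4,g')\to(\Hyp^4,b)$, with a small vector field $P\in C^{3,\alpha}_\gamma$. Outside a compact set, $h'=\Psi_*g'-b\in C^{2,\alpha}_\gamma$ solves the Einstein--DeTurck equation, whose linear part is $\frac12(\Delta_L+2n)h'$. Thus $(\Delta_L+2n)h'\in C^{0,\alpha}_{2\gamma}$. Since $2\gamma>3$, the second isomorphism gives $h'\in C^{2,\alpha}_\beta$ for all $\beta\in(2,3)$.

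\step{2}{The volume growth of $(M,g)$ is that of $\Hyp^{n+1}$.}
Fix $o\in M$. Let $V(s)$ be the volume of the geodesic ball $B^g_s(o)$, and let $V_b(s)$ be the volume of a hyperbolic ball of radius $s$. For almost every $s$, the perimeter of $B^g_s(o)$ is $V'(s)$. Set $G=V_b'-nV_b$. Then $G'(s)=n|\SSS^n|e^{-s}\sinh^{n-1}s$, so $G(s)\sim c\,e^{(n-2)s}$ with $c>0$.

By the Bishop--Gromov theorem, $\vartheta=V'/V_b'$ is nonincreasing and at most $1$. Hence $V\geq\vartheta V_b$ and $V'-nV\leq\vartheta G$. By Step 1, the function $d_g(o,\cdot)-r$ is bounded on the end. Therefore $\vartheta_\infty=\lim\vartheta=\lim V/V_b$ is positive.

For large $s$, let $F_s\subset\Hyp^{n+1}$ be the bounded region enclosed by the image of $\pa B^g_s(o)$ in the chart. Its hyperbolic volume and perimeter differ from $V(s)$ and $V'(s)$ by $O(e^{(n-\beta)s})$. Define $s'$ by $V_b(s')=\Vol_b(F_s)$, so that $e^{n(s'-s)}\to\vartheta_\infty$. The isoperimetric inequality of $\Hyp^{n+1}$ gives
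\[
G(s')\leq|\pa F_s|_b-n\Vol_b(F_s)\leq\vartheta(s)\,G(s)+O(e^{(n-\beta)s}).
\]
We divide by $G(s)$ and let $s\to\infty$. Since $\beta>2$, we obtain $\vartheta_\infty^{(n-2)/n}\leq\vartheta_\infty$, so $\vartheta_\infty=1$. The equality case of the Bishop--Gromov theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PMT}]
Inequality \eqref{main} is Proposition \ref{prop:ineq}, and both sides vanish for $\Hyp^{n+1}$. Suppose that equality holds for $g$. Let $g'$ agree with $g$ outside a compact set, and let $q$ be as in Lemma \ref{lem:conf} for $g'$. Applying Proposition \ref{prop:ineq} to the corrected metric, we get
\begin{equation}\label{var}
0\leq m_{VR}(g')-m_{VR}(g)-\int_Mq\,dV_{g'}+C\int_Mq^2\,dV_{g'}.
\end{equation}
First we take $g'=g$ and $q=s\psi\,(\Ro+n(n+1))$, with $\psi\in C_c^\infty(M)$, $\psi\geq0$, and $s>0$ small. This shows that $\Ro\equiv-n(n+1)$. Next we take $g'=g+sh'$, with $h'$ compactly supported and $|s|$ small, and $q=\Ro_{g'}+n(n+1)$. Then \eqref{var} becomes
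\[
0\leq s\int_M\langle\Ric+ng,h'\rangle\,dV+O(s^2).
\]
Hence $\Ric=-ng$, and Proposition \ref{prop:einstein} applies.

It remains to compute the infimum. Given $N$ and a small $\theta>0$, we choose a metric on $N$ with $\Ro\geq-n(n+1)$ and volume at most $\cV(N)+\theta$. We join it to $\Hyp^{n+1}$ by a compact neck of volume at most $\theta$ on which $\Ro\geq-n(n+1)-1$. The resulting manifold $(M,g')$ has $\wh M=N$ and $m_{VR}(g')\leq2n(\cV(N)+2\theta)$. We apply Lemma \ref{lem:conf} with a function $-1\leq q\leq0$ which equals $-1$ on the neck and whose support has volume at most $2\theta$. This yields a metric with $\Ro\geq-n(n+1)$ and mass at most $2n\cV(N)+C\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
By the Gauss equation, $\pa\Omega_o$ is strictly convex. Set
\[
m_V(g)=2\int_{\pa\Omega}(H_o-H)\,dA+2n\big(\Vol_g(\Omega)-\Vol_b(\Omega_o)\big).
\]
McCormick \cite[Theorem C and Proposition 3.2]{McC26} proved the following: if $m_{VR}\geq0$ holds in dimension $n+1$, then under our assumptions $m_V(g)\geq0$, and $m_V(g)=0$ forces $H=H_o$. Thus Theorem \ref{thm:PMT} gives the inequality. Equality clearly holds for $\Omega_o$.

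Assume now that $m_V(g)=0$. For small $q$ supported in the interior, we solve \eqref{lin} with $v=0$ on $\pa\Omega$. The conformal change preserves the boundary metric and the condition $H>0$, and it adds $\frac a2\pa_\eta v$ to $H$. Integrating \eqref{lin}, we see that Lemma \ref{lem:conf} holds for $m_V$. So does \eqref{var}, and as before we get $\Ric=-ng$.

Let $A$ and $A_o$ be the two second fundamental forms of $\pa\Omega$. Since $H=H_o$, the Gauss and Codazzi equations show that $|A|=|A_o|$ and that $A-A_o$ is trace-free and divergence-free. We place the origin inside $\Omega_o$ and set $u=\cosh r$. On $\pa\Omega_o$ we have $\pa_\eta u>0$, and the intrinsic Hessian of $u$ is $u\,b-(\pa_\eta u)A_o$. Therefore
\[
0=\int_{\pa\Omega}\langle A-A_o,\na du\rangle\,dA=-\int_{\pa\Omega}\pa_\eta u\,\langle A-A_o,A_o\rangle\,dA=\frac12\int_{\pa\Omega}\pa_\eta u\,|A-A_o|^2\,dA,
\]
so $A=A_o$. Gluing $\Omega$ to $\Hyp^{n+1}\setminus\Omega_o$ thus gives a $C^{1,1}$ Einstein metric, which is smooth in harmonic coordinates. By Proposition \ref{prop:einstein}, the glued manifold is isometric to $\Hyp^{n+1}$. On the connected exterior region, this isometry is the restriction of an isometry of $\Hyp^{n+1}$. Hence $\Omega$ is isometric to $\Omega_o$.
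\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG08} L.~Andersson, M.~Cai and G.~J. Galloway, \emph{Rigidity and positivity of mass for asymptotically hyperbolic manifolds}, Ann. Henri Poincar\'e \textbf{9} (2008), 1--33.

\bibitem{BZ26} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BC14} S.~Brendle and O.~Chodosh, \emph{A volume comparison theorem for asymptotically hyperbolic manifolds}, Comm. Math. Phys. \textbf{332} (2014), 839--846.

\bibitem{BW26a} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{BW26b} S.~Brendle and Y.~Wang, \emph{On the spacetime positive energy theorem in arbitrary dimension}, preprint, 2026.

\bibitem{Cho16} O.~Chodosh, \emph{Large isoperimetric regions in asymptotically hyperbolic manifolds}, Comm. Math. Phys. \textbf{343} (2016), 393--443.

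\bibitem{CDLS05} P.~T. Chru\'sciel, E.~Delay, J.~M. Lee and D.~N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. \textbf{69} (2005), 111--136.

\bibitem{DKM} M.~Dahl, K.~Kr\"oncke and S.~McCormick, \emph{A volume-renormalized mass for asymptotically hyperbolic manifolds}, arXiv:2307.06196.

\bibitem{DJ10} S.~Dutta and M.~Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. \textbf{224} (2010), 525--538.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gro18} M.~Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{GL80} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.

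\bibitem{Jia26} R.~Jia, \emph{The Schoen--Yau--Schick obstruction in all dimensions}, arXiv:2611.24429.

\bibitem{KOP} K.~Kr\"oncke, F.~Oronzio and A.~Pinoy, \emph{Green functions and a positive mass theorem for asymptotically hyperbolic 3-manifolds}, arXiv:2506.07108.

\bibitem{LeB96} C.~LeBrun, \emph{Four-manifolds without Einstein metrics}, Math. Res. Lett. \textbf{3} (1996), 133--147.

\bibitem{Lee06} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no.~864.

\bibitem{LQS17} G.~Li, J.~Qing and Y.~Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. \textbf{369} (2017), 4385--4413.

\bibitem{McC26} S.~McCormick, \emph{Scalar curvature, volume comparison and renormalised volume}, arXiv:2612.12750.

\bibitem{Mia02} P.~Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

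\bibitem{MS73} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{PY99} J.~Petean and G.~Yun, \emph{Surgery and the Yamabe invariant}, Geom. Funct. Anal. \textbf{9} (1999), 1189--1199.

\bibitem{Qin03} J.~Qing, \emph{On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003), 1141--1153.

\bibitem{SY79} R.~Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

\bibitem{SY81} R.~Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{SY22} R.~Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry, vol.~24, International Press, 2022, 441--480.

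\bibitem{Wit81} E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}

\end{document}
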